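\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\DeclareMathOperator\val{val}
\DeclareMathOperator\Hom{Hom}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Halt}{\mathrm{Halt}}
\newcommand{\Nin}{N_{\mathrm{in}}}
\newcommand{\Ntop}{N_{\mathrm{top}}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title{Uncomputability in the space of actions modulo weak equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} The Bernoulli shift represents the least weak equivalence class of free actions of a countable group, and this class records what randomized local algorithms can achieve. We show that it has no effective description when the group contains a product of two nonamenable groups. To each Turing machine we assign a local constraint. If the machine halts, the constraint can be satisfied almost everywhere in every free action. If it does not, no factor of i.i.d.\ satisfies the constraint with probability greater than an arbitrarily small prescribed constant. For $\F_2 \times \F_2$ we show further that a single finite-dimensional set of factor of i.i.d.\ statistics is not computable. The main tool is a family of commuting local linear operators for which a system of equations is approximately solvable over the Bernoulli shift only if it is exactly solvable in a tensor product of two free algebras. We also show that for a product of two nonamenable groups the simplex of free stable weak equivalence classes is not a Poulsen simplex, and thereby answer a question of Burton. \end{abstract}

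\section{Introduction.}

Let $\Gamma$ be a countably infinite group with a fixed enumeration $\gamma_1,\gamma_2,\ldots$. All actions are measure-preserving actions on standard probability spaces. For an action $\Gamma \curvearrowright^a (X,\mu)$, let $C_{n,k}(a) \subseteq [0,1]^{n \times k \times k}$ be the closure of the set of arrays $(\mu(\gamma_p A_i \cap A_j))_{p,i,j}$, where $A_1,\ldots,A_k$ ranges over the measurable partitions of $X$.

\begin{definition} \cite{K} An action $a$ is \textbf{weakly contained} in an action $b$ if $C_{n,k}(a) \subseteq C_{n,k}(b)$ for all $n$ and $k$. They are \textbf{weakly equivalent} if equality always holds. \end{definition}

Hausdorff convergence of all the sets $C_{n,k}$ makes the set of weak equivalence classes into a compact metrizable space \cite{AbEl,RTD,Bu}; see \cite{BK} for a survey. We write $\mathrm{FR}_\sim(\Gamma)$ for the subspace of classes of free actions. Burton \cite{Bu} studied the topology and convex structure of these spaces and described them completely for amenable groups, where $\mathrm{FR}_\sim(\Gamma)$ is a single point.

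For any $\Gamma$ the space $\mathrm{FR}_\sim(\Gamma)$ has a least element, which by a theorem of Ab\'ert and Weiss \cite{AW} is the class of the Bernoulli shift $s$ on $[0,1]^\Gamma$. To describe this class is to say which local statistics can be approximated by factors of i.i.d., or equivalently by randomized local algorithms \cite{HLS}. This can be phrased as an optimization problem.

\begin{definition} A \textbf{rule} $\Pi$ consists of a finite alphabet $\Sigma$, a finite \textbf{window} $F \subseteq \Gamma$ containing the identity, and a set of allowed patterns in $\Sigma^F$. Given $\Gamma \curvearrowright^a (X,\mu)$, a \textbf{labeling} is a measurable map $f : X \to \Sigma$. It \textbf{satisfies} $\Pi$ at $x$ if $(f(\gamma x))_{\gamma \in F}$ is allowed. The \textbf{value} of $\Pi$ in $a$ is \[ \val_a(\Pi) = \sup_f \mu(\{x : f \mbox{ satisfies } \Pi \mbox{ at } x\}). \] \end{definition}

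We call a compact subset of $\mathbb{R}^d$ \textbf{computable} if an algorithm, given a rational $\epsilon > 0$, produces a finite set of rational points within Hausdorff distance $\epsilon$ of it. Suppose that $\Gamma$ is finitely generated, has solvable word problem and is enumerated effectively. Then the sets $C_{n,k}(s)$ can be approximated from inside by listing the partitions which depend on finitely many binary digits of finitely many coordinates. If $\Gamma$ is also amenable, then $C_{n,k}(s)$ consists of the statistics of all invariant processes, so linear programming approximates it from outside. In that case these sets, and the numbers $\val_s(\Pi)$, are computable.

For nonamenable groups there are further obstructions to weak containment in $s$. They come from spectral gaps, from entropy inequalities and from the overlap method of Gamarnik and Sudan \cite{GS}. One would like a complete list. Our main theorem shows that in general no effective list exists.

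\begin{theorem} \label{thm1} Suppose $\Gamma$ contains a subgroup $G \times H$ with $G$ and $H$ nonamenable, and let $\delta > 0$. There are a finite set $F \subseteq \Gamma$ and an algorithm which assigns to each Turing machine $M$ a rule $\Pi_M$ with window $F$ such that the following hold.
\begin{description}
\item{(1)} If $M$ halts, then every free action of $\Gamma$ has a labeling which satisfies $\Pi_M$ almost everywhere.
\item{(2)} If $M$ does not halt, then $\val_s(\Pi_M) \leq \delta$.
\end{description} \end{theorem}

This applies for example to the product $\F_2 \times \F_2$ of two free groups and to $\mathrm{SL}_n(\mathbb{Z})$ for $n \geq 4$.

\begin{corollary} \label{cor1} For $\Gamma$ as in Theorem \ref{thm1} and $n$ sufficiently large, no algorithm enumerates the pairs consisting of an integer $k$ and a rational linear inequality valid on $C_{n,k}(s)$. Moreover no algorithm, given $k$ and $\epsilon$, approximates $C_{n,k}(s)$ within Hausdorff distance $\epsilon$. The same is true of the image $\{C_{n,k}(a) : a \mbox{ is free}\}$ of $\mathrm{FR}_\sim(\Gamma)$ in the hyperspace of compact sets. \end{corollary}

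Undecidability is familiar for \emph{exact} solutions of local constraints, for instance on grids \cite{Br}. Those constructions cannot tolerate a fixed density of errors, since values on $\mathbb{Z}^2$ are computable. The closest precedents for Theorem \ref{thm1} are $\mathrm{MIP}^* = \mathrm{RE}$ \cite{MIP} and the theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} that the sofic value of a subgroup test cannot be approximated. There the supremum ranges over all finite-dimensional strategies or all finite actions, whereas here the action is fixed. Our proof does not use these results.

In Section \ref{sec2} we relate values to the sets $C_{n,k}$. In Section \ref{sec3} we let a tensor product $R$ of two free algebras act on vector-valued labelings by local operators, and we construct $R$-linear maps into $R$ which vanish on a prescribed sparse set. In Section \ref{sec4} we deduce that a linear system over $R$ with an approximate solution over the Bernoulli shift has an exact solution in $R$. The permitted density of errors does not depend on the system. Solvability over $R$ encodes the word problem for monoids, and this gives Theorem \ref{thm1} in Section \ref{sec5}.

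Several ingredients come from earlier work. The operators are parity check maps of expander codes \cite{SS}, and codes on square complexes of the kind used here are central to \cite{DELLM,PK}. Bartholdi \cite{Bar} used generic coefficients to construct injective local linear maps which lower the dimension over any nonamenable group. Austin, Bowen and Shriver \cite{ABS} used parity checks to build actions which are not weakly contained in a Bernoulli shift. The comparison of two correlated runs of a local algorithm comes from \cite{GS}, and our encoding of the word problem is a linear version of Mihailova's construction \cite{Mi}.

The alphabet in Theorem \ref{thm1} depends on the machine. In Section \ref{sec6} we show that the uncomputability is already present in one finite-dimensional set.

\begin{theorem} \label{thm2} If $\Gamma$ contains $\F_2 \times \F_2$, then there are $n$ and $k$ such that neither $C_{n,k}(s)$ nor its convex hull is computable. \end{theorem}

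In Section \ref{sec7} we turn to convexity. Actions $a$ and $b$ are \textbf{stably weakly equivalent} if $a \times \iota$ and $b \times \iota$ are weakly equivalent, where $\iota$ is the trivial action on $[0,1]$. The stable classes of free actions form a simplex $\mathrm{FR}_{\sim_s}(\Gamma)$ whose extreme points are the classes of ergodic actions \cite{BTD,Bu}. Burton proved that for free groups it is a Poulsen simplex, meaning that the extreme points are dense. His proof approximates free actions by ergodic actions in the uniform topology, and he asked whether this is possible for every group without property (T) \cite[Question 6.1]{Bu}. The case $\Gamma = \F_2 \times \F_2$ of the following gives a negative answer.

\begin{theorem} \label{thm3} Let $\Gamma = G \times H$ with $G$ and $H$ nonamenable. There is a free action of $\Gamma$ which is not a limit of ergodic actions, either in the uniform topology or in the space of stable weak equivalence classes. In particular $\mathrm{FR}_{\sim_s}(\Gamma)$ is not a Poulsen simplex. \end{theorem}

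\section{Values and local statistics.} \label{sec2}

It is convenient to allow weights. For $\phi : \Sigma^F \to \mathbb{Q}$ put \[ \val_a(\phi) = \sup_f \int_X \phi\bigl((f(\gamma x))_{\gamma \in F}\bigr) \, d\mu(x). \] Rules correspond to indicator functions.

\begin{lemma} \label{lemval} Suppose $1 \in F \subseteq \{\gamma_1,\ldots,\gamma_n\}$ and let $k = |\Sigma|^{|F|}$. From $\phi$ one can compute a rational linear functional $L_\phi$ such that $\val_a(\phi)$ is the maximum of $L_\phi$ on $C_{n,k}(a)$ for every $a$. \end{lemma}

\begin{proof} Index partitions by $\Sigma^F$ and let \[ L_\phi = \sum_\pi \phi(\pi) \mu(A_\pi) - 2\|\phi\|_\infty \sum_{\gamma \in F} \ \sum_{\pi(\gamma) \neq \pi'(1)} \mu(\gamma A_\pi \cap A_{\pi'}). \] Given a partition, let $f = \pi(1)$ on $A_\pi$. The double sum bounds the measure of the set of points whose pattern under $f$ differs from the index of their piece. Hence $L_\phi \leq \val_a(\phi)$. Conversely, if we partition $X$ by the patterns of a labeling $f$, then the double sum vanishes and $L_\phi$ is the integral associated with $f$. \end{proof}

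So $a \mapsto \val_a(\phi)$ is continuous on the space of weak equivalence classes. By Fubini's theorem $\val_{a \times \iota} = \val_a$, so it is also continuous on the space of stable classes, which is topologized through $a \mapsto a \times \iota$. Directly from the definition, it is continuous in the uniform topology, and its value on a weighted disjoint union of actions is the corresponding weighted average.

\section{A module structure on labelings.} \label{sec3}

Fix $\Delta = G \times H \leq \Gamma$ with $G$ and $H$ nonamenable, and fix an integer $r \geq 1$.

\subsection{Ports and operators.}

Suppose we are given elements $g_{j,i} \neq 1$ of $G$ for $j \leq r$ and $i \leq D$, with repetitions allowed. A \textbf{$G$-port} is a triple $\alpha = (j,i,\pm)$. We put $g_\alpha = g_{j,i}^{\pm 1}$ and $\bar\alpha = (j,i,\mp)$. In any $\Delta$-set we say that $\alpha$ \textbf{leads} from $x$ to $g_\alpha x$. Let $\rho \geq 1$ be the norm of $\sum_\alpha g_\alpha$ on $\ell^2(G)$.

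The ratio $\rho/D$ can be made arbitrarily small. Indeed, by Kesten's criterion \cite{Kes} some finite symmetric $S \subseteq G$ has $\|\sum_{g \in S} g\| \leq c|S|$ with $c < 1$. The sum of the $|S|^t$ products of length $t$ has norm at most $c^t|S|^t$. This also bounds the number of products equal to $1$, and deleting those does not increase the norm. Take $t$ large and use the remaining list for each $j$.

We define $H$-ports $\beta$, elements $h_\beta \in H$ and numbers $D'$, $\rho'$ in the same way. Choosing the elements of $G$ first and those of $H$ second, we arrange that \begin{equation} \label{eqpar} D \geq 100\rho, \qquad D' \geq 100\, rD\rho'. \end{equation} The asymmetry is used in Proposition \ref{propext}. Distances in a $\Delta$-set refer to the graph whose edges are given by the ports.

Let $\K$ be a finite field with more than $(2r+1)D'$ elements. In $U = \K^D$ choose vectors $e_1,\ldots,e_D$, a vector $p_0$, and a vector $p_\alpha$ for each $G$-port, so that any $D$ members of this list are linearly independent. Distinct points of the curve $t \mapsto (1,t,\ldots,t^{D-1})$ will do. Choose $e'_i$, $p'_0$ and $p'_\beta$ in $U' = \K^{D'}$ in the same way, and put \[ W = U \otimes U', \qquad w = p_0 \otimes p'_0. \]

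Let $X$ be a $\Delta$-set. Write a function $\psi : X \to W$ as $\sum_i e_i \otimes \psi_i$ and define \begin{equation} \label{eqtheta} (\theta_j \psi)(x) = \sum_{i=1}^D \Bigl( p_{(j,i,+)} \otimes \psi_i(x) - p_{(j,i,-)} \otimes \psi_i(g_{j,i}^{-1} x) \Bigr). \end{equation} Define $\theta'_j$ by the same formula on the second tensor factor, using the $H$-ports. Each $\theta_j$ commutes with each $\theta'_{j'}$. Thus the functions $X \to W$ form a left module over the tensor product of free algebras \[ R = \K\langle \theta_1,\ldots,\theta_r \rangle \otimes \K\langle \theta'_1,\ldots,\theta'_r \rangle. \] We regard $\Delta$ as a $\Delta$-set under left multiplication. For $x \in X$ define $\psi_x : \Delta \to W$ by $\psi_x(v) = \psi(vx)$. The map $\psi \mapsto \psi_x$ is $R$-linear.

\subsection{Local extension.}

Throughout, $\Hom$ denotes $\K$-linear maps. For $\zeta \in \Hom(U,R)$ put \[ P_{(j,i,+)}\zeta = \zeta(p_{(j,i,+)}) - \theta_j \zeta(e_i), \qquad P_{(j,i,-)}\zeta = \zeta(p_{(j,i,-)}), \qquad P_0\zeta = \zeta(p_0). \] Define $Q_\beta$ and $Q_0$ on $\Hom(U',R)$ analogously. Applying these formulas in one tensor factor gives maps \[ P_\alpha : \Hom(W,R) \to \Hom(U',R), \qquad Q_\beta : \Hom(W,R) \to \Hom(U,R). \] Since the two families of generators of $R$ commute, we have $P_\alpha Q_\beta = Q_\beta P_\alpha$. A \textbf{$G$-index} is a $G$-port or the symbol $0$, and similarly for $H$.

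\begin{lemma} \label{lemloc} Let $I$ be a set of at most $D/2$ $G$-indices and let $J$ be a set of at most $D'/2$ $H$-indices.
\begin{description}
\item{(1)} The map $\zeta \mapsto (P_\alpha \zeta)_{\alpha \in I}$ from $\Hom(U,R)$ to $R^I$ is onto.
\item{(2)} Let $b_\alpha \in \Hom(U',R)$ and $c_\beta \in \Hom(U,R)$ satisfy $Q_\beta b_\alpha = P_\alpha c_\beta$ for all $\alpha \in I$ and $\beta \in J$. Then some $Z \in \Hom(W,R)$ has $P_\alpha Z = b_\alpha$ for all $\alpha \in I$ and $Q_\beta Z = c_\beta$ for all $\beta \in J$.
\end{description} \end{lemma}

\begin{proof} The formulas for the $P_\alpha$ with $\alpha \in I$ involve at most $D$ of the chosen vectors, which are therefore independent. For $\alpha \in I$ let $\lambda_\alpha \in U^*$ take the value $1$ at $p_\alpha$ and vanish on the other vectors involved. For $\sigma \in R$ and $\alpha' \in I$, the operator $P_{\alpha'}$ sends $\lambda_\alpha(\cdot)\sigma$ to $\sigma$ if $\alpha' = \alpha$ and to $0$ otherwise. This proves (1). For (2), choose $\lambda'_\beta$ in the same way and set \[ Z(e \otimes e') = \sum_{\alpha \in I} \lambda_\alpha(e) b_\alpha(e') + \sum_{\beta \in J} \lambda'_\beta(e') c_\beta(e) - \sum_{\alpha \in I, \beta \in J} \lambda_\alpha(e) \lambda'_\beta(e') Q_\beta b_\alpha. \] Under $P_\alpha$ the first sum becomes $b_\alpha$ and the other two cancel. Under $Q_\beta$ the second becomes $c_\beta$ and the other two cancel. \end{proof}

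\subsection{Homomorphisms vanishing on a closed set.}

\begin{definition} A set $Y \subseteq \Delta$ is \textbf{closed} if from each $v \notin Y$ at most $8\rho$ $G$-ports and at most $8\rho'$ $H$-ports lead into $Y$. \end{definition}

\begin{proposition} \label{propext} Let $Y \subseteq \Delta$ be closed, let $o \in \Delta \setminus Y$, and let $B \subseteq G$ and $B' \subseteq H$ be finite. There are $Z_v \in \Hom(W,R)$ for $v \in B \times B'$ such that the following hold for all ports $\alpha$ and $\beta$.
\begin{description}
\item{(i)} $Z_v = 0$ if $v \in Y$.
\item{(ii)} $Z_v(w) = 1$ if $v = o$, and $Z_v(w) = 0$ otherwise.
\item{(iii)} $P_\alpha Z_v = P_{\bar\alpha} Z_{g_\alpha v}$ and $Q_\beta Z_v = Q_{\bar\beta} Z_{h_\beta v}$ whenever both sides are defined.
\item{(iv)} $P_\alpha Z_v = 0$ if $g_\alpha v \in Y$; $Q_\beta Z_v = 0$ if $h_\beta v \in Y$; and $P_\alpha Q_\beta Z_v = 0$ if $g_\alpha h_\beta v \in Y$.
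\end{description} \end{proposition}

\begin{proof} Testing $\sum_\alpha g_\alpha$ on an indicator function shows that every nonempty finite subset of $G$ has a point from which at most $\rho$ ports lead into that subset. Putting such a point last and repeating, we order $B$ so that from each point at most $\rho$ ports lead to earlier points. Order $B'$ similarly with $\rho'$, and order $B \times B'$ lexicographically.

We construct the $Z_v$ in this order, maintaining (i)--(iv) for the maps already defined. If $v \in Y$, put $Z_v = 0$. Then (iii) follows from (iv) at the earlier neighbors of $v$, and the rest is clear.

Suppose $v \notin Y$. Let $I$ be the set of $G$-ports which lead from $v$ to an earlier point or into $Y$, and let $J_0$ be the analogous set of $H$-ports. Then $|I| \leq 9\rho$ and $|J_0| \leq 9\rho'$. For $\alpha \in I$ and $\beta \in J_0$ put
\[ b_\alpha = \begin{cases} 0 & \mbox{if } g_\alpha v \in Y, \\ P_{\bar\alpha} Z_{g_\alpha v} & \mbox{otherwise,} \end{cases} \qquad c_\beta = \begin{cases} 0 & \mbox{if } h_\beta v \in Y, \\ Q_{\bar\beta} Z_{h_\beta v} & \mbox{otherwise.} \end{cases} \]
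We claim that $Q_\beta b_\alpha = P_\alpha c_\beta$. If neither $g_\alpha v$ nor $h_\beta v$ lies in $Y$, then both are earlier than $v$, and so is $g_\alpha h_\beta v$. By (iii), both sides then equal $P_{\bar\alpha} Q_{\bar\beta} Z_{g_\alpha h_\beta v}$. If $g_\alpha v \in Y$ and $h_\beta v \notin Y$, the left side is zero. The right side is $P_\alpha Q_{\bar\beta} Z_{h_\beta v}$, which is zero by (iv) at $h_\beta v$. The reverse case is symmetric, and if both points lie in $Y$ then both sides are zero.

Next we provide for the last part of (iv). Let \[ J_1 = \{ \beta \notin J_0 : \mbox{there is a port } \alpha \mbox{ with } g_\alpha v \notin Y \mbox{ and } g_\alpha h_\beta v \in Y \}. \] There are $2rD$ choices of $\alpha$, and closedness at $g_\alpha v$ allows at most $8\rho'$ ports $\beta$ for each. So $|J_1| \leq 16rD\rho'$. If $\beta \in J_1$ then $h_\beta v \notin Y$, so the set $I_\beta = \{\alpha : g_\alpha h_\beta v \in Y\}$ has at most $8\rho$ elements. Since $17\rho \leq D/2$, Lemma \ref{lemloc}(1) gives $c_\beta \in \Hom(U,R)$ with \[ P_\alpha c_\beta = Q_\beta b_\alpha \quad (\alpha \in I), \qquad P_\alpha c_\beta = 0 \quad (\alpha \in I_\beta \setminus I). \] In the same way choose $c_0$ with $P_\alpha c_0 = Q_0 b_\alpha$ for $\alpha \in I$, and with $P_0 c_0$ equal to $1$ if $v = o$ and to $0$ otherwise.

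The set $J = J_0 \cup J_1 \cup \{0\}$ has at most $26rD\rho' \leq D'/2$ elements by (\ref{eqpar}). Let $Z_v$ be given by Lemma \ref{lemloc}(2). Then (ii) holds because $Z_v(w) = P_0 c_0$. Condition (iii) and the first two parts of (iv) hold by the choice of $b_\alpha$ and $c_\beta$. Finally suppose $g_\alpha h_\beta v \in Y$. If $\alpha \in I$, then $P_\alpha Q_\beta Z_v = Q_\beta b_\alpha$. This vanishes either because $b_\alpha = 0$, or because $Q_\beta Z_{g_\alpha v} = 0$ by (iv) at $g_\alpha v$. The case $\beta \in J_0$ is symmetric. In the remaining case $g_\alpha v \notin Y$, so $\beta \in J_1$ and $\alpha \in I_\beta \setminus I$. Then $P_\alpha Q_\beta Z_v = P_\alpha c_\beta = 0$. \end{proof}

By a \textbf{system} we mean a matrix $A \in R^{p \times q}$ together with a column $m \in R^p$. It is \textbf{solvable} if $Az = m$ for some $z \in R^q$. Given $\chi : X \to \K$ and $u : X \to W^q$, we consider the equation \begin{equation} \label{eqmain} Au = m(\chi w) \end{equation} between functions from $X$ to $W^p$. If $Az = m$, then for any $\chi$ the function $u = z(\chi w)$ satisfies (\ref{eqmain}) everywhere. The following is a converse which tolerates errors.

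\begin{corollary} \label{corfin} Let $\chi : \Delta \to \K$ and $u : \Delta \to W^q$ be finitely supported and satisfy (\ref{eqmain}) outside a closed set $Y$. If $\chi(o) \neq 0$ for some $o \notin Y$, then the system is solvable. \end{corollary}

\begin{proof} Let $t$ bound the degrees of the entries of $A$ and $m$. Choose $B \times B'$ to contain all points within distance $t+1$ of the supports of $\chi$ and $u$. With $Z_v$ as in Proposition \ref{propext}, put $Z(\psi) = \sum_{v \in B \times B'} Z_v(\psi(v))$.

Suppose that $\psi$ takes the value $e_i \otimes e'$ at a point $v$ and vanishes elsewhere, and that $v$ and its neighbors lie in $B \times B'$. Writing $\alpha = (j,i,+)$, we get from (\ref{eqtheta}) and (iii) that \[ Z(\theta_j \psi) - \theta_j Z(\psi) = (P_\alpha Z_v)(e') - (P_{\bar\alpha} Z_{g_\alpha v})(e') = 0. \] The same holds for $\theta'_j$. By linearity and induction on the degree, $Z(\sigma\psi) = \sigma Z(\psi)$ whenever $\sigma \in R$ has degree at most $t$ and $\psi$ is $\chi w$ or a component of $u$.

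By (i), $Z$ annihilates each component of $Au - m(\chi w)$. By (ii), $Z(\chi w) = \chi(o)$. Therefore $A\,Z(u) = m\,\chi(o)$, and we divide by the nonzero scalar $\chi(o)$. \end{proof}

\section{Linear equations over the Bernoulli shift.} \label{sec4}

In this section $(X,\mu)$ is the space $[0,1]^\Gamma$ of the Bernoulli shift. Its Koopman representation on $L^2_0(X,\mu)$ is contained in a multiple of the regular representation (see \cite{KT}). So on this space $\sum_\alpha g_\alpha$ has norm at most $\rho$ and $\sum_\beta h_\beta$ has norm at most $\rho'$. Put $C = 4rD'$.

\begin{lemma} \label{lemclo} Every Borel set $E$ with $\mu(E) < 1/C$ is contained in a Borel set $\hat{E}$ with $\mu(\hat{E}) \leq 2\mu(E)$, such that from each $x \notin \hat{E}$ at most $4\rho$ $G$-ports and at most $4\rho'$ $H$-ports lead into $\hat{E}$. \end{lemma}

\begin{proof} For $S \subseteq X$ let $S^+$ be the set of points from which more than $4\rho$ $G$-ports or more than $4\rho'$ $H$-ports lead into $S$. Suppose $\mu(S) \leq 2/C$. The number of $G$-ports leading from a random point into $S$ has mean $2rD\mu(S) \leq 1 \leq \rho$ and variance at most $\rho^2\mu(S)$. By Chebyshev's inequality it exceeds $4\rho$ with probability at most $\mu(S)/9$. The same applies to $H$, so $\mu(S^+) \leq \frac{2}{9}\mu(S)$.

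Let $E_0 = E$ and $E_{t+1} = E \cup E_t^+$. These sets increase, and $\mu(E_t) \leq 2\mu(E)$ by induction. Since there are finitely many ports, their union $\hat{E}$ satisfies $\hat{E}^+ \subseteq \hat{E}$. \end{proof}

\begin{theorem} \label{thmlin} Suppose that the system $(A,m)$ is not solvable. Let $\chi : X \to \K$ and $u : X \to W^q$ be measurable, and let $E$ be the set on which (\ref{eqmain}) fails. Then \begin{equation} \label{eqlin} 1 - \sum_{c \in \K} \mu(\chi^{-1}(c))^2 \leq C\mu(E). \end{equation} \end{theorem}

\begin{proof} Both sides are continuous in $(\chi,u)$ under convergence in measure. So we may assume that $\chi$ and $u$ are Borel and depend only on the coordinates in a finite set $T \subseteq \Gamma$. We may also assume $\mu(E) < 1/C$.

Let $x$ be a random point with law $\mu$, and obtain $x'$ by resampling its coordinates in $T$ independently. Then $x'$ has law $\mu$, and the left side of (\ref{eqlin}) is the probability that $\chi(x) \neq \chi(x')$. The labels of $vx$ depend only on the coordinates of $x$ in $v^{-1}T$, and this set meets $T$ for only finitely many $v$. Hence the functions $\chi_x - \chi_{x'}$ and $u_x - u_{x'}$ on $\Delta$ are finitely supported. By linearity they satisfy (\ref{eqmain}) outside \[ Y = \{ v \in \Delta : vx \in \hat{E} \mbox{ or } vx' \in \hat{E} \}. \] This set is closed by Lemma \ref{lemclo}. If $1 \notin Y$, Corollary \ref{corfin} gives $\chi(x) = \chi(x')$. The probability that $1 \in Y$ is at most $2\mu(\hat{E}) \leq 4\mu(E)$. \end{proof}

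Note that $C$ does not depend on the system. We now express Theorem \ref{thmlin} in terms of rules. Say that a system has \textbf{degree one} if all entries of $A$ and $m$ lie in the span of $1$, the $\theta_j$ and the $\theta'_j$.

\begin{proposition} \label{proprule} For each $\delta > 0$ there are a window $F$ and an algorithm which assigns to each system of degree one a rule $\Pi$ with window $F$, with the following properties. If the system is solvable, then every free action has a labeling satisfying $\Pi$ almost everywhere. Otherwise $\val_s(\Pi) \leq \delta$. If no $\theta'_j$ occurs in the system, then $\Pi$ depends only on the coordinates in $F \cap G$. \end{proposition}

\begin{proof} The alphabet is $\K \times W^q$, so a labeling is a pair $(\chi,u)$. Write $g_* = g_{1,1}$. Call $x$ good if (\ref{eqmain}) holds at $x$ and $\chi(g_* x) \neq \chi(x)$. Choose $t$ with $4^{-t}(2C+1) \leq \delta$. The rule is satisfied at $x$ if $g_{\alpha_1} \cdots g_{\alpha_t} x$ is good for all $G$-ports $\alpha_1,\ldots,\alpha_t$. The assertions about the window are clear. The algorithm uses only finitely many products in $\Gamma$, and these do not depend on the system.

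In a free action, the graph joining $x$ to $g_*x$ has degree at most $2$, so it has a Borel coloring $\chi$ by three elements of $\K$ \cite{KST}. If $Az = m$, then taking $u = z(\chi w)$ makes almost every point good.

Suppose the system is not solvable. Take any labeling of the Bernoulli shift, let $S$ be the set of points which are not good, and let $\epsilon = \mu(S)$. By Theorem \ref{thmlin}, $\chi$ is constant on a set of measure at least $1 - C\epsilon$. Thus $\chi(g_*x) = \chi(x)$ on a set of measure at least $1 - 2C\epsilon$, and so $\epsilon \geq 1/(2C+1)$. The averaging operator $\mathcal{A} = (2rD)^{-1}\sum_\alpha g_\alpha$ has norm at most $1/2$ on $L^2_0$. On the set $S'$ where the rule is satisfied we have $\mathcal{A}^t 1_S = 0$. Hence \[ \epsilon^2 \mu(S') \leq \|\mathcal{A}^t(1_S - \epsilon)\|_2^2 \leq 4^{-t}\epsilon, \] which gives $\mu(S') \leq \delta$. \end{proof}

\section{Undecidability of the Bernoulli class.} \label{sec5}

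Number the Turing machines by positive integers, and let $\Halt$ be the set of numbers of those which halt. Consider the semigroup with generators $a_1,a_2,a_3,a_4$ and relations \begin{equation} \label{eqrel} a_3 a_1^\ell = a_4 a_2^\ell \end{equation} for $\ell \in \Halt$. If $\ell \notin \Halt$, then (\ref{eqrel}) fails in this semigroup. Indeed, every word derived from $a_3a_1^\ell$ has length $\ell+1$ and contains $a_3$ or $a_4$ only in the first position, so no relation can change its last letter.

Murskii's theorem \cite{Mu} states that a finitely generated semigroup with a recursively enumerable set of defining relations embeds in a finitely presented semigroup. Adjoining an identity, we obtain a finitely presented monoid $\Lambda$ with generators $a_1,\ldots,a_r$, $r \geq 4$, in which (\ref{eqrel}) holds exactly when $\ell \in \Halt$. From now on we use this value of $r$.

For a word $v$ in the $a_j$, let $v(\theta)$ and $v(\theta')$ be the corresponding monomials in $R$. Let $A_0$ be the row whose entries are the elements $\theta_j - \theta'_j$, together with $v(\theta) - v'(\theta)$ for each defining relation $v = v'$ of $\Lambda$. Put \[ m_\ell = \theta_3\theta_1^\ell - \theta_4\theta_2^\ell. \]

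\begin{lemma} \label{lemword} The system $(A_0,m_\ell)$ is solvable if and only if $\ell \in \Halt$. \end{lemma}

\begin{proof} Solvability means that $m_\ell$ belongs to the right ideal $\mathcal{J}$ generated by the entries of $A_0$. Make the monoid algebra $\K[\Lambda]$ a right $R$-module by setting $\xi \cdot \theta_j = \xi a_j$ and $\xi \cdot \theta'_j = a_j \xi$. The map $\sigma \mapsto 1 \cdot \sigma$ annihilates $\mathcal{J}$, so $m_\ell \in \mathcal{J}$ implies (\ref{eqrel}).

Conversely, for a word $v_1$ let $v_1^*$ be its reverse. Induction on the length gives $v_1(\theta) \equiv v_1^*(\theta')$ modulo $\mathcal{J}$, since $\theta_j v_1(\theta) \equiv \theta'_j v_1(\theta) = v_1(\theta)\theta'_j$. Hence for any words $v_1,v,v_2$ we have \[ (v_1 v v_2)(\theta) \equiv v(\theta)\, v_1^*(\theta')\, v_2(\theta) \pmod{\mathcal{J}}. \] If $v = v'$ is a defining relation, then replacing $v$ by $v'$ does not change the right side modulo $\mathcal{J}$. So words which are equal in $\Lambda$ give congruent monomials. \end{proof}

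\begin{proof} \textbf{(of Theorem \ref{thm1})} Let $\ell$ be the number of $M$. Replace the equation $A_0z = m_\ell$ by the two equations $z_0 = 1$ and $A_0z - m_\ell z_0 = 0$. Suppose a term $\tau\sigma z_i$ occurs, where $\tau$ is a generator of $R$ and $\sigma$ is a monomial of positive degree. Introduce a new unknown $z'$, replace the term by $\tau z'$, and add the equation $z' - \sigma z_i = 0$. These steps preserve solvability and terminate in a system of degree one. Now apply Proposition \ref{proprule} and Lemma \ref{lemword}. \end{proof}

\begin{proof} \textbf{(of Corollary \ref{cor1})} Take $\delta = 1/2$, and take $n$ with $F \subseteq \{\gamma_1,\ldots,\gamma_n\}$. Let $k$ and $L$ be given by Lemma \ref{lemval} for $\Pi_M$. The inequality $L \leq 1/2$ holds on $C_{n,k}(s)$ exactly when $M$ does not halt, and the set of such machines is not recursively enumerable. Moreover, both $\max_{C_{n,k}(s)} L$ and the infimum of $\max_{C_{n,k}(a)} L$ over free actions $a$ equal $1$ if $M$ halts and are at most $1/2$ otherwise. Either of the approximations in the statement would distinguish these cases. \end{proof}

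\section{A single uncomputable set of statistics.} \label{sec6}

Suppose now that $\Gamma$ contains $\F_2 \times \F_2$. We may take $G$ to be free with the $g_{j,i}$ as a basis, since then $\rho = 2\sqrt{2rD-1}$ \cite{Kes2}, and likewise for $H$. We work in the free part of the Bernoulli shift, where each $G$-orbit is a tree. Let $B_j$ be the ball of radius $j$ in $G$. Let $h$ be one of the generators of $H$, acting on functions by $(h\psi)(x) = \psi(h^{-1}x)$. It commutes with the $\theta_j$.

The idea is to compute $m_\ell(\chi w)$ inside sparse cones of height $\ell$. The cones are described with a fixed alphabet, and their height is controlled by weights. A labeling will consist of the following data:
\begin{itemize}
\item a set $N$, partitioned into \textbf{inner} points $\Nin$ and \textbf{top} points $\Ntop$;
\item a set $O \subseteq N$ of \textbf{roots}, and for each point of $N \setminus O$ a $G$-port, called its \textbf{arrow};
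\item functions $y_1,y_2 : X \to W$ and $u : X \to W^q$, where $q$ is the length of the row $A_0$.
\end{itemize}
The \textbf{seeds} are the points of $S = O \setminus h(O \cap \Nin)$. Let $E$ be the set of $x$ at which one of the following fails.
\begin{description}
\item{(a)} If $x$ is inner then $B_1hx \subseteq N$. If $x$ is an inner root then $hx$ is a root.
\item{(b)} If $x$ and $g_\alpha x$ lie in $N$, then both are inner or both are top, and either $x$ has arrow $\alpha$ or $g_\alpha x$ has arrow $\bar\alpha$.
\item{(c)} $y_i = 1_S w + \theta_i h(1_{\Nin} y_i)$ at $x$, for $i = 1,2$.
\item{(d)} $A_0u = \theta_3(1_{\Ntop} y_1) - \theta_4(1_{\Ntop} y_2)$ at $x$.
\end{description}
For $\ell \geq 1$ put $\lambda = |B_\ell| + 1$ and \[ \Phi_\ell = \lambda\mu(O) - \mu(N) - \mu(S)\sum_{j=0}^\ell (\lambda - |B_j|). \] Let $V_\ell$ be the size of a ball of radius $10\ell$ in $\Delta$, and let $K_\ell = (C+|B_{\ell+1}|+1)V_\ell$.

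\begin{lemma} \label{lemyes} If $\ell \in \Halt$, then some labeling has $\mu(E) = 0$, $\Phi_\ell = 0$ and $\mu(S) \geq 1/V_\ell$. \end{lemma}

\begin{proof} Let $S$ be a Borel set which is maximal among sets whose points are at mutual distance greater than $10\ell$ \cite{KST}. Then $\mu(S) \geq 1/V_\ell$. Let $N$ be the union of the layers $B_jh^jz$ for $z \in S$ and $0 \leq j \leq \ell$, the top layers being those with $j = \ell$. The root of a layer is $h^jz$, and all its arrows point toward the root. Put $y_i = \sum_{j=0}^\ell (\theta_i h)^j(1_S w)$. The $j$th summand is supported on the $j$th layers. Thus (a)--(c) hold and $\Phi_\ell = 0$. The right side of (d) is $m_\ell(1_{h^\ell S} w)$, so Lemma \ref{lemword} provides $u$. \end{proof}

\begin{lemma} \label{lemno} If $\ell \notin \Halt$, then every labeling has $\mu(S) \leq K_\ell(K_\ell\,\mu(E) - \Phi_\ell)$. \end{lemma}

\begin{proof} The height of a root $z$ is the least $j \geq 0$ with $h^{-j}z \in S$, or $\infty$ if there is none. If it is at least $j$, then $h^{-1}z,\ldots,h^{-j}z$ are inner roots. Let $O_j$ be the set of roots of height $j$ for $j \leq \ell$, and let $O_{\ell+1}$ consist of the remaining roots. Then $\mu(S) = \mu(O_0) \geq \cdots \geq \mu(O_\ell)$. Let $E^*$ be the $10\ell$-neighborhood of $E$.

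Suppose $z \in O_j \setminus E^*$. Applying (a) and (b) to successive layers, starting at $h^{-j}z$, shows that $B_jz \subseteq N$ and that this ball is entirely inner or entirely top. These balls are pairwise disjoint. Otherwise the geodesic between two roots would lie in $N \setminus E$. By (b) each of its edges would carry an arrow, which is impossible because it has more edges than interior points. Put $N_j = B_j(O_j \setminus E^*)$ and $N' = N \setminus \bigcup_{j \leq \ell+1} N_j$. Disjointness gives \[ \mu(N) \geq \mu(N') + \sum_{j=0}^{\ell+1} |B_j|\,\mu(O_j) - |B_{\ell+1}|\,\mu(E^*), \] and hence \[ |B_{\ell+1}|\,\mu(E^*) - \Phi_\ell \geq \mu(N') + \sum_{j=0}^\ell (\lambda - |B_j|)(\mu(S) - \mu(O_j)) + (|B_{\ell+1}| - \lambda)\mu(O_{\ell+1}). \] The coefficients on the right are at least $1$. So the set $E' = E^* \cup N' \cup O_{\ell+1} \cup (S \setminus h^{-\ell}O_\ell)$ satisfies \begin{equation} \label{eqdef} \mu(E') \leq (|B_{\ell+1}|+1)\mu(E^*) - \Phi_\ell \leq K_\ell\,\mu(E) - \Phi_\ell. \end{equation}

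We claim that, on the set of points at distance more than $3\ell$ from $E'$, we have \[ S = N_0, \qquad \Nin = \bigcup_{j < \ell} N_j, \qquad \Ntop = N_\ell, \qquad B_1hN_j \subseteq N_{j+1} \quad (j < \ell). \] Indeed, such a point lies neither in $N'$ nor in $N_{\ell+1}$. Suppose it lies in $B_jz$ or in $B_{j+1}hz$, where $z \in O_j \setminus E^*$ and $j < \ell$. The seed $h^{-j}z$ is within distance $2\ell$, so it is not in $E'$, and therefore $h^{\ell-j}z \in O_\ell$. It follows that $z$ is inner and $hz \in O_{j+1} \setminus E^*$. Suppose instead that the point lies in $B_\ell z$ with $z \in O_\ell \setminus E^*$. Then $z$ is a top point, since otherwise (a) would give $hz \in O_{\ell+1}$. This proves the claim.

At distance more than $3\ell+2$ from $E'$, equation (c) therefore splits over the disjoint sets $N_j$ into \[ 1_{N_0}y_i = 1_S w, \qquad 1_{N_{j+1}}y_i = \theta_i h(1_{N_j}y_i) \quad (j < \ell). \] Put $\chi = 1_{h^\ell S}$. Iterating, we get $1_{\Ntop}y_i = \theta_i^\ell(\chi w)$ at distance more than $5\ell+2$ from $E'$. By (d), the equation $A_0u = m_\ell(\chi w)$ holds outside the $10\ell$-neighborhood of $E'$. Lemma \ref{lemword} and Theorem \ref{thmlin} give \[ \min(\mu(S),1-\mu(S)) \leq 2\mu(S)(1-\mu(S)) \leq CV_\ell\,\mu(E'). \] Also $1 - \mu(S) \geq \mu(O_\ell) \geq \mu(S) - \mu(E')$. Hence $\mu(S) \leq (CV_\ell+1)\mu(E') \leq K_\ell\,\mu(E')$, and (\ref{eqdef}) completes the proof. \end{proof}

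\begin{proof} \textbf{(of Theorem \ref{thm2})} Membership in $S$, $O$, $N$ and $E$ is determined by patterns in $\Sigma^F$, where $\Sigma$ and $F$ do not depend on $\ell$. So from $\ell$ we can compute $\phi_\ell : \Sigma^F \to \mathbb{Q}$ whose integral for any labeling is $\mu(S) - K_\ell(K_\ell\,\mu(E) - \Phi_\ell)$. By Lemmas \ref{lemyes} and \ref{lemno}, $\val_s(\phi_\ell) \geq 1/V_\ell$ if $\ell \in \Halt$ and $\val_s(\phi_\ell) \leq 0$ otherwise. By Lemma \ref{lemval} these values are the maxima of a computable sequence of linear functionals on one set $C_{n,k}(s)$. If this set or its convex hull were computable, we could decide membership in $\Halt$. \end{proof}

\section{The simplex of stable weak equivalence classes.} \label{sec7}

In this section $\Gamma = G \times H$, where $G$ and $H$ are arbitrary nonamenable groups.

\begin{lemma} \label{lemsep} There is a rule $\Pi_G$ with window contained in $G$ such that $\val_s(\Pi_G) \leq 1/100$, while some action of $G$ has a labeling satisfying $\Pi_G$ almost everywhere. \end{lemma}

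\begin{proof} The equation $\theta_1z_1 + \cdots + \theta_rz_r = 1$ has no solution in $R$, as one sees from constant terms. Let $\Pi_G$ be the rule which Proposition \ref{proprule} assigns to it for $\delta = 1/100$.

We claim that the map $\Theta : (W^G)^r \to W^G$ given by $\Theta u = \sum_j \theta_ju_j$ is onto. Its image is a compact subspace. If it is proper, then it is annihilated by a nonzero finitely supported family $(\zeta_g)_{g \in G}$ in $W^*$. By (\ref{eqtheta}), $\zeta_g(p_\alpha \otimes e') = \zeta_{g_\alpha g}(p_{\bar\alpha} \otimes e')$ for all $g$, $\alpha$ and $e' \in U'$. Choose $g$ in the support from which at most $\rho$ ports lead into the support. Then $\zeta_g$ vanishes on $p_\alpha \otimes U'$ for at least $D$ ports $\alpha$. So $\zeta_g = 0$, a contradiction.

Choose $\chi$ on the Bernoulli shift of $G$ with $\chi(g_*x) \neq \chi(x)$ almost everywhere, and consider the pairs $(x,u)$ with $\Theta u = \chi_x w$. The group $G$ acts on these pairs, translating the argument of $u$ on the right. The fiber over $x$ is a coset of the compact group $\ker\Theta$, and the Haar measures on the fibers define an invariant measure. The labeling $(x,u) \mapsto (\chi(x),u(1))$ satisfies $\Pi_G$ almost everywhere. \end{proof}

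\begin{proof} \textbf{(of Theorem \ref{thm3})} Let $\Pi_G$ and an action $b$ of $G$ be given by Lemma \ref{lemsep}. Exchanging the roles of the factors throughout the construction gives a rule $\Pi_H$ and an action $b'$ of $H$. Regard $b$ and $b'$ as actions of $\Gamma$, and let $c$ be the disjoint union of $s$ and $s \times b \times b'$ with equal weights. This action is free.

Consider three rules for pairs of labelings. The first asks that one labeling satisfy $\Pi_G$ and the other satisfy $\Pi_H$. Its value in $c$ is at least $1/2$. The second asks that at least one of two labelings satisfy $\Pi_G$, and the third is the same for $\Pi_H$. Their values in $c$ are at most $0.51$.

Suppose $c$ is a limit of ergodic actions in either topology. By Section \ref{sec2}, some ergodic $\Gamma \curvearrowright^a (X,\mu)$ has the first value above $0.49$ and the other two below $0.52$. Choose labelings $f$ and $f'$ which satisfy $\Pi_G$ and $\Pi_H$ respectively on a common set $S$ with $\mu(S) > 0.49$. For $h \in H$, the labeling $x \mapsto f(h^{-1}x)$ satisfies $\Pi_G$ on $hS$, because $h$ commutes with the window. Thus $\mu(S \cup hS) < 0.52$. Likewise $\mu(S \cup gS) < 0.52$ for $g \in G$. It follows that $\mu(S \setminus \gamma S) < 0.06$, and so $\mu(S \cap \gamma S) > 0.43$, for every $\gamma \in \Gamma$.

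By ergodicity the constant function $\mu(S)$ lies in the closed convex hull of the translates of $1_S$ in $L^2(X,\mu)$. Hence $\mu(S)^2 \geq 0.43$, which contradicts $\mu(S) < 0.52$. \end{proof}

Our arguments use two commuting nonamenable subgroups, and the proof of Theorem \ref{thmlin} uses the independence of the coordinates of the Bernoulli shift. We do not know whether uncomputability persists without these features.

\begin{question} Is there a hyperbolic group satisfying the conclusion of Theorem \ref{thm1}? Is there any free action $a$ of $\F_2 \times \F_2$ for which the sets $C_{n,k}(a)$ are computable uniformly in $n$ and $k$? \end{question}

\end{document}
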